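\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{indentfirst}

\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{ques}[thm]{Question}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\one}{\mathbf{1}}

\title{Graphs without isolated vertices have odd induced subgraphs on two sevenths of their vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that in an $n$-vertex graph without isolated vertices one can always find at least $2n/7$ vertices inducing a subgraph with all degrees odd. The constant $2/7$ is optimal; the previous record was about $1/5$. The same bound holds when the parity of the degree is prescribed arbitrarily at each vertex.
\end{abstract}

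\section{Introduction}

The study of degree parities in induced subgraphs goes back to the following result of Gallai (see \cite[Problem 5.17]{Lovasz}).

\begin{thm}[Gallai]\label{gallai}
The vertex set of any graph can be split into two parts, each inducing a subgraph with all degrees even.
\end{thm}

The larger part contains at least half of the vertices, and paths show that the fraction $1/2$ cannot be increased. The corresponding problem for odd degrees has turned out to be much harder. Call a graph \emph{odd} if all its degrees are odd. An odd graph has no isolated vertices, so one considers only host graphs with $\delta(G)\ge 1$. Write
$$
f_o(G)=\max\{|S| : S\subseteq V(G),\ G[S]\text{ is odd}\},
$$
and for $n\ge 2$ let
$$
f_o(n)=\min\{f_o(G) : |V(G)|=n,\ \delta(G)\ge 1\}.
$$

Caro \cite{Car94} proved that $f_o(n)=\Omega(\sqrt n)$, and Scott \cite{Sco92} that $f_o(n)=\Omega(n/\log n)$. The folklore conjecture that $f_o(n)$ is linear was confirmed by Ferber and Krivelevich \cite{FK}, who obtained $f_o(n)\ge n/10000$. The constant was later raised to $2/21$ by Gutin, Hao and Zhou \cite{GHZ}, and then to $1/5$ by Zeng \cite{Zeng}, who also remarked that his argument can give marginally more. In the other direction, Caro \cite{Car94} observed that the complement of the $7$-cycle has $f_o=2$. This leaves the following question (see \cite{deg4,Zeng}).

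\begin{ques}\label{question}
Is it true that $f_o(n)\ge 2n/7$ for all $n\ge 2$?
\end{ques}

Ai, Guo, Gutin, Hao and Yeo \cite{deg4} proved the bound $2n/7$ for graphs of maximum degree at most four. Even for bipartite graphs the known constant was only slightly above $1/4$, see \cite{GGHSZZ}.

We answer Question \ref{question} affirmatively.

\begin{thm}\label{main}
If $G$ is an $n$-vertex graph without isolated vertices, then $f_o(G)\ge 2n/7$.
\end{thm}

Our argument leads naturally to a more general setting. A \emph{labelling} of $G$ is a function $\ell:V(G)\to\F$. A set $S\subseteq V(G)$ is \emph{$\ell$-admissible} if every $v\in S$ has degree congruent to $\ell(v)$ modulo $2$ in $G[S]$. Let $h_\ell(G)$ be the largest size of an $\ell$-admissible set; thus $h_\ell(G)=f_o(G)$ for $\ell\equiv 1$. For $\delta(G)\ge 1$ and arbitrary $\ell$, the lower bounds $n/10004$, $2n/21$ and $2n/11$ on $h_\ell(G)$ were obtained in \cite{parity}, \cite{GHZ} and \cite{GGHSZZ}, respectively. We prove the following statement, which contains Theorem \ref{main}.

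\begin{thm}\label{labelled}
If $G$ is an $n$-vertex graph without isolated vertices, then $h_\ell(G)\ge 2n/7$ for every labelling $\ell$.
\end{thm}

Scott \cite{Sco92} conjectured that $f_o(G)\ge n/\chi(G)$ whenever $\delta(G)\ge 1$. This fails for bipartite graphs \cite{WW}, and follows from Zeng's bound for $\chi(G)\ge 5$. Theorem \ref{main} confirms it for $\chi(G)=4$ as well, so that only the case $\chi(G)=3$ remains. The theorem also determines $f_o(n)$ exactly.

\begin{corol}\label{exact}
For every $n\ge 2$ we have $f_o(n)=2\lceil n/7\rceil$.
\end{corol}

\begin{proof}
An odd graph has an even number of vertices, so Theorem \ref{main} gives $f_o(n)\ge 2\lceil n/7\rceil$.

For the upper bound we use Caro's example $H=\overline{C_7}$. If $H[S]$ is odd, then $|S|$ is even, and therefore all degrees in $C_7[S]$ are even. Since $|S|\le 6$, the graph $C_7[S]$ is a forest, so it has no edges. Hence $|S|\le 3$, and by parity $|S|\le 2$. As $H$ is connected, it has a connected induced subgraph $H_r$ on $r$ vertices for each $2\le r\le 7$, and $f_o(H_r)=2$. Now let $k=\lceil n/7\rceil$. Then $2k\le n\le 7k$, so we can write $n=r_1+\dots+r_k$ with $2\le r_i\le 7$. The disjoint union of $H_{r_1},\dots,H_{r_k}$ has no isolated vertices and has $f_o=2k$.
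\end{proof}

The proof of Theorem \ref{labelled} is self-contained. Two of its ingredients have appeared before: Lemma \ref{half} is due to Guo, Gutin, Hao, Shi, Zhang and Zhou \cite{GGHSZZ}, and Lemma \ref{third} is a version of a lemma of Ai, Guo, Gutin and Zhou \cite{edges}. The new steps are Lemmas \ref{unfrozen} and \ref{key}, and the way two different labellings are played against each other in Section \ref{sec:proof}.

\section{Auxiliary results}\label{sec:aux}

All vectors and matrices are over $\F$, and all congruences are modulo $2$. We write $\one_S$ for the indicator vector of a set $S$, and $[P]$ for the number which is $1$ if the statement $P$ holds and $0$ otherwise. The \emph{weight} of a vector is the size of its support. The number of neighbors of a vertex $v$ in a set $S$ is denoted by $d(v,S)$.

We begin with two standard facts from linear algebra.

\begin{lemma}\label{weight}
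Let $U$ be a finite set, let $K$ be a linear subspace of $\F^U$, and let $y\in\F^U$.
\begin{enumerate}[(i)]
\item Some vector in $y+K$ has weight at least $\dim K$.
\item If no coordinate vanishes identically on $K$, then some vector in $y+K$ has weight at least $|U|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a set of $\dim K$ coordinates onto which $K$ projects bijectively, and so some vector in $y+K$ equals $1$ on all of them. This gives (i). In (ii), each coordinate of a uniformly random vector in $y+K$ equals $1$ with probability $1/2$.
\end{proof}

The second fact is the algebraic form of Theorem \ref{gallai}.

\begin{lemma}\label{diagonal}
The diagonal of a symmetric matrix $M$ over $\F$ lies in the column space of $M$.
\end{lemma}

\begin{proof}
If $Mz=0$, then $\sum_i M_{ii}z_i=z^{\top}Mz=0$, since the off-diagonal terms cancel in pairs. Thus the diagonal is orthogonal to $\ker M$. By symmetry, $(\ker M)^\perp$ is the column space of $M$.
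\end{proof}

For the rest of this section, fix a graph $G$ with vertex set $V$ and adjacency matrix $A$, and a labelling $\ell$. Call a vector $x\in\F^V$ \emph{admissible} if its support is $\ell$-admissible, that is, if $(Ax)_v=\ell(v)$ whenever $x_v=1$. With each vertex $v$ we associate three affine functions on $\F^V$:
\begin{eqnarray*}
g_{v,0}(x)&=&(Ax)_v+\ell(v)\,,\\
g_{v,1}(x)&=&(Ax)_v+\ell(v)+x_v+1\,,\\
g_{v,2}(x)&=&x_v\,.
\end{eqnarray*}
Their sum is identically $1$, so at any point $x$ either exactly one of them or all three of them equal $1$. The latter happens precisely when $x_v=1$ and $(Ax)_v\ne\ell(v)$. Consequently:
\begin{enumerate}[(a)]
\item if for every $v$ at least one of $g_{v,0}(x),g_{v,1}(x),g_{v,2}(x)$ is $0$, then $x$ is admissible;
\item if $x$ is admissible, then for every $v$ exactly one of $g_{v,0}(x),g_{v,1}(x),g_{v,2}(x)$ is $1$.
\end{enumerate}

By (a), we can look for admissible vectors by choosing one equation $g_{v,i}(x)=0$ at each vertex. Such a system need not have a solution, and we use an auxiliary set $T\subseteq V$ to guarantee that it does. Divide the vertices outside $T$ according to whether their degree into $T$ has the right or the wrong parity:
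\begin{eqnarray*}
R=R(T)&=&\{v\in V\setminus T: d(v,T)\equiv \ell(v)\}\,,\\
W=W(T)&=&V\setminus (T\cup R)\,.
\end{eqnarray*}
Define $\tau:T\cup W\to\{0,1,2\}$ as follows. For $w\in W$ put $\tau(w)=2$, and for $t\in T$ let $\tau(t)\in\{0,1\}$ be given by
\begin{equation}\label{tau}
\tau(t)\equiv d(t,T)+\ell(t)\,.
\end{equation}
A \emph{$T$-rule} is any function $\sigma:D\to\{0,1,2\}$, with $T\cup W\subseteq D\subseteq V$, which extends $\tau$. It is \emph{complete} if $D=V$. For a $T$-rule $\sigma$ set
$$
X(\sigma)=\{x\in\F^V: g_{v,\sigma(v)}(x)=0\text{ for all }v\in D\}\,,
$$
and write $X_T=X(\tau)$. Note that $X(\sigma)\subseteq X_T$, and that by (a) all vectors in $X(\sigma)$ are admissible when $\sigma$ is complete.

The point of these definitions is that the equations at the vertices of $R$ can be chosen freely.

\begin{lemma}\label{consistent}
For every $T\subseteq V$ and every $T$-rule $\sigma$, the affine space $X(\sigma)$ is nonempty.
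\end{lemma}

\begin{proof}
Extending $\sigma$ if necessary, we may assume that it is complete. Let $Y=\{v:\sigma(v)\in\{0,1\}\}$, so that $T\subseteq Y\subseteq T\cup R$. Let $M$ be the symmetric matrix obtained from the adjacency matrix of $G[Y]$ by putting $\sigma(v)$ in the diagonal position $(v,v)$ for each $v\in Y$. A vector $x$ belongs to $X(\sigma)$ if and only if it vanishes outside $Y$ and
$$
M\,x|_Y=\ell|_Y+\sigma|_Y\,.
$$
By Lemma \ref{diagonal}, the vector $\sigma|_Y$ lies in the column space of $M$. So does $\ell|_Y$, since $M\one_T=\ell|_Y$: at the vertices of $T$ this is \eqref{tau}, and at the vertices of $Y\setminus T$ it is the definition of $R$. Hence the system is solvable.
\end{proof}

The following bound was proved in \cite{GGHSZZ} by extending the odd-cut method of Zeng \cite{Zeng}. We include a short proof in the present language.

\begin{lemma}\label{half}
For every $T\subseteq V$ we have $h_\ell(G)\ge |R(T)|/2$.
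\end{lemma}

\begin{proof}
The nonempty affine space $X_T$ is defined by $|V|-|R|$ equations, so it is a translate of a linear space $C$ of dimension at least $|R|$. By Lemma \ref{weight}(i) there is $c\in C$ of weight at least $|R|$. Extend $\tau$ to a complete $T$-rule $\sigma$ by setting, for $v\in R$,
$$
\sigma(v)=\begin{cases}2&\text{if }c_v=0,\\ (Ac)_v&\text{if }c_v=1.\end{cases}
$$
Then each function $g_{v,\sigma(v)}$ is invariant under adding $c$: for $v\in R$ by the choice of $\sigma(v)$, and for $v\notin R$ because $c\in C$. By Lemma \ref{consistent} we can pick $x\in X(\sigma)$, and then also $x+c\in X(\sigma)$. Both vectors are admissible, and their supports together cover the support of $c$. So one of them has weight at least $|R|/2$.
\end{proof}

Ai, Guo, Gutin and Zhou \cite{edges} showed that every graph has a random even induced subgraph on whose indicator vector each nonzero linear form takes each value with probability at least $1/3$. They also used Schur complements to pass from even subgraphs to odd ones. The next lemma is a dual form of their result, adapted to the spaces $X_T$. The proof below uses the same three hyperplanes at a vertex as theirs.

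\begin{lemma}\label{third}
Let $T\subseteq V$, and let $f_1,\dots,f_m:\F^V\to\F$ be affine functions, not necessarily distinct, none of which vanishes identically on $X_T$. Then there is an admissible $x\in X_T$ such that $f_j(x)=1$ for at least $m/3$ indices $j$.
\end{lemma}

\begin{proof}
We prove the statement with $X_T$ replaced by $X=X(\sigma)$, for an arbitrary $T$-rule $\sigma$ with domain $D$, by induction on $m+|V\setminus D|$.

If $\sigma$ is complete, then all vectors in $X$ are admissible. Each $f_j$ equals $1$ on at least half of $X$, so we are done by averaging.

Otherwise fix $v\in V\setminus D$, and for $i=0,1,2$ let
$$
X_i=\{x\in X: g_{v,i}(x)=0\}\,.
$$
This is the space of the $T$-rule obtained from $\sigma$ by assigning the value $i$ to $v$, and so it is nonempty by Lemma \ref{consistent}. If for some $i$ none of the $f_j$ vanishes identically on $X_i$, we apply the induction hypothesis to this larger rule.

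We may therefore assume that for each $i$ there is an index $j(i)$ such that $f_{j(i)}$ vanishes on $X_i$. The zero set of $f_{j(i)}$ in $X$ is a proper affine subspace of $X$, and it contains $X_i$, which has codimension at most one in $X$. Hence it equals $X_i$, that is,
$$
f_{j(i)}=g_{v,i}\quad\text{on }X\,.
$$
The indices $j(0),j(1),j(2)$ are distinct. Indeed, if two of the functions $g_{v,0},g_{v,1},g_{v,2}$ coincided on $X$, then the third would be identically $1$ on $X$, and the corresponding $X_i$ would be empty. Remove $f_{j(0)},f_{j(1)},f_{j(2)}$ from the list, and apply the induction hypothesis to the same rule $\sigma$. We get an admissible $x\in X$ at which at least $(m-3)/3$ of the remaining functions equal $1$. By (b), one of the three removed functions equals $1$ at $x$ as well.
\end{proof}

We would like to apply Lemma \ref{third} to the coordinate functions $x_v$ with $v\in T\cup R$, but some of them may be constant on $X_T$. Call a vertex $v\in T\cup R$ \emph{frozen} (with respect to $T$) if $x_v$ takes the same value for all $x\in X_T$. Every frozen vertex has a simple certificate.

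\begin{lemma}\label{certificate}
If $v\in T\cup R$ is frozen, then there is a nonempty set $U_v\subseteq T$ such that
\begin{align}
d(y,U_v)&\equiv [y=v] &&\text{for all }y\in (T\cup R)\setminus U_v\,,\label{outside}\\
d(y,U_v)&\equiv [y=v]+\tau(y) &&\text{for all }y\in U_v\,.\label{inside}
\end{align}
\end{lemma}

\begin{proof}
Let $B$ be the matrix with rows indexed by $T$, columns indexed by $T\cup R$, and entries $B_{ty}=A_{ty}+\tau(t)[t=y]$. All vectors in $X_T$ vanish on $W$, and their restrictions to $T\cup R$ form a translate of $\ker B$. As $v$ is frozen, $\one_{\{v\}}$ is orthogonal to $\ker B$, and hence is a sum of rows of $B$. Let $U_v\ne\emptyset$ be the set indexing these rows. Comparing the entries in column $y$ gives \eqref{outside} and \eqref{inside}.
\end{proof}

It turns out that frozen vertices in $R$ cost nothing, since their certificates can be used to make up for the loss.

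\begin{lemma}\label{unfrozen}
Let $T\subseteq V$, and assume that no vertex of $T$ is frozen. Then
$$
h_\ell(G)\ge \frac{|T|+|R(T)|}{3}\,.
$$
\end{lemma}

\begin{proof}
Let $Z\subseteq R$ be the set of frozen vertices. Lemma \ref{consistent}, applied to the rule which assigns $2$ to all of $R$, shows that some vector in $X_T$ vanishes on $R$. Hence every vector in $X_T$ vanishes on $Z$.

Choose sets $U_v$, $v\in Z$, as in Lemma \ref{certificate}. Let $U\subseteq T$ be their union, and let $K$ be the span of the vectors $\one_{U_v}$, $v\in Z$. By \eqref{outside} we have $(A\one_{U_v})_y=[y=v]$ for all $v,y\in Z$. So these vectors are linearly independent, and $\dim K=|Z|$.

We claim that if $x\in X_T$ is admissible and $v\in Z$, then $x'=x+\one_{U_v}$ is also an admissible vector in $X_T$. For $t\in T$ we have $t\ne v$, and so \eqref{outside} and \eqref{inside} give
$$
g_{t,\tau(t)}(x')+g_{t,\tau(t)}(x)\equiv d(t,U_v)+\tau(t)[t\in U_v]\equiv 0\,.
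$$
Also, $x'$ vanishes on $W$. Thus $x'\in X_T$, and in particular $(Ax')_t=\ell(t)$ for every $t\in T$ with $x'_t=1$. For $y\in R\setminus\{v\}$ we have $x'_y=x_y$ and, by \eqref{outside}, $(Ax')_y=(Ax)_y$. Finally, $x'_v=0$. This proves the claim.

Now let $Q=(T\cup R)\setminus(Z\cup U)$. No vertex of $Q$ is frozen, so Lemma \ref{third} yields an admissible $x\in X_T$ with at least $|Q|/3$ ones in $Q$. By the claim, all vectors in $x+K$ are admissible, and they all agree with $x$ on $Q$. No coordinate in $U$ vanishes identically on $K$. Therefore, by Lemma \ref{weight}, some vector in $x+K$ has at least
$$
\max\left\{|Z|,\frac{|U|}{2}\right\}\ge \frac13\cdot|Z|+\frac23\cdot\frac{|U|}{2}=\frac{|Z|+|U|}{3}
$$
ones in $U$. Its weight is at least $(|Q|+|Z|+|U|)/3=(|T|+|R|)/3$.
\end{proof}

Two distinct vertices $u,v$ are \emph{twins} if $N(u)\setminus\{v\}=N(v)\setminus\{u\}$; they may or may not be adjacent. We say that $\ell$ \emph{respects twins} if $\ell(u)=\ell(v)$ for every pair of twins $u,v$.

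We now come to the central lemma. It gets rid of frozen vertices in $T$ by an extremal choice of $T$.

\begin{lemma}\label{key}
Assume that $G$ has no isolated vertices and that $\ell$ respects twins. Then for every $T\subseteq V$,
$$
8h_\ell(G)\ge 2|T|+3|R(T)|\,.
$$
\end{lemma}

\begin{proof}
Put $\Phi(T)=2|T|+3|R(T)|$. It suffices to prove the inequality for one set $T$ maximizing $\Phi$, and we take such a set of the smallest possible size. Write $R=R(T)$ and $W=W(T)$. We will show that no vertex of $T$ is frozen. Lemmas \ref{unfrozen} and \ref{half} then give
$$
8h_\ell(G)=6h_\ell(G)+2h_\ell(G)\ge 2(|T|+|R|)+|R|=\Phi(T)\,,
$$
as required.

Suppose that $v\in T$ is frozen. Let $U=U_v$ be as in Lemma \ref{certificate}, and let $T'=T\setminus U$. We determine $R(T')$, using $d(y,T')\equiv d(y,T)+d(y,U)$. If $y\in R$, then $d(y,U)$ is even by \eqref{outside}, and so $y\in R(T')$. If $y\in U$, then \eqref{tau} and \eqref{inside} give
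\begin{equation}\label{newparity}
d(y,T')\equiv \ell(y)+[y=v]\,,
\end{equation}
so $y\in R(T')$ exactly when $y\ne v$. If $y\in W$, then $y\in R(T')$ exactly when $d(y,U)$ is odd; let $b$ be the number of such vertices of $W$. Altogether,
$$
\Phi(T')-\Phi(T)=-2|U|+3|U\setminus\{v\}|+3b=|U|+3b-3[v\in U]\,.
$$
Since $T'$ is a proper subset of $T$, this difference is negative by the choice of $T$. It follows that
$$
v\in U,\qquad b=0,\qquad |U|\le 2\,.
$$
The first two of these, together with \eqref{outside}, show that every vertex of $V\setminus U$ has an even number of neighbors in $U$.

If $U=\{v\}$, this means that $v$ is isolated, contrary to our assumption. If $U=\{u,v\}$ with $u\ne v$, it means that $u$ and $v$ are twins. As $T'$ contains neither of them, $d(u,T')=d(v,T')$. By \eqref{newparity} we get $\ell(u)=\ell(v)+1$, which is impossible because $\ell$ respects twins. Hence no vertex of $T$ is frozen.
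\end{proof}

\section{Proof of Theorem \ref{labelled}}\label{sec:proof}

Here is the idea. To make use of Lemma \ref{key} we need a set $T$ with large $\Phi(T)$, and a natural candidate is one for which every vertex outside $T$ has the right parity. The complements of such sets are exactly the admissible sets of a second labelling, obtained from $\ell$ by adding the degrees. Adding the degrees once more brings us back to $\ell$. So Lemma \ref{key} bounds each of the two optima from below in terms of the other, and the two inequalities together produce the constant $2/7$. This works whenever $\ell$ respects twins, which covers Theorem \ref{main}. Twins with different labels are removed by induction.

We use induction on $n$, the case $n=0$ being trivial. Let $G$ be a graph on a vertex set $V$ of size $n>0$ with $\delta(G)\ge 1$, and let $\ell$ be a labelling of $G$.

Assume first that $\ell$ respects twins. Define a labelling $\ell'$ by
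$$
\ell'(v)\equiv \ell(v)+d(v)\,,
$$
where $d(v)$ is the degree of $v$ in $G$. Twins have equal degrees, so $\ell'$ respects twins too. Let $S$ be an $\ell'$-admissible set of size $h_{\ell'}(G)$, and put $T=V\setminus S$. Every $v\in S$ satisfies
$$
d(v,T)=d(v)-d(v,S)\equiv d(v)+\ell'(v)\equiv \ell(v)\,.
$$
Thus $R(T)=S$ with respect to $\ell$, and Lemma \ref{key} gives
$$
8h_\ell(G)\ge 2(n-|S|)+3|S|=2n+h_{\ell'}(G)\,.
$$
Since $\ell(v)\equiv\ell'(v)+d(v)$, the same argument with the two labellings exchanged gives
$$
8h_{\ell'}(G)\ge 2n+h_{\ell}(G)\,.
$$
Therefore $h=\min\{h_\ell(G),h_{\ell'}(G)\}$ satisfies $8h\ge 2n+h$, and we conclude that $h_\ell(G)\ge h\ge 2n/7$.

It remains to treat the case where there are twins $u_0,u_1$ with $\ell(u_0)=0$ and $\ell(u_1)=1$. Let
$$
P=N(u_0)\setminus\{u_1\}=N(u_1)\setminus\{u_0\}\,,
$$
and let $I$ be the set of isolated vertices of $G-\{u_0,u_1\}$. As $\delta(G)\ge 1$, we have $I\subseteq P$. Write $I=I_0\cup I_1$, where $I_j$ consists of the vertices of $I$ with label $j$. The graph $G'=G-(\{u_0,u_1\}\cup I)$ has $n'=n-2-|I|$ vertices, none of them isolated. By the induction hypothesis, $G'$ has a set $S_0$ admissible for the labelling $y\mapsto \ell(y)$, and a set $S_1$ admissible for the labelling $y\mapsto\ell(y)+[y\in P]$, each of size at least $2n'/7$.

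There are no edges inside $I$ or between $I$ and $V(G')$, so $S_0\cup I_0$ is $\ell$-admissible in $G$. Next, let $i\in\{0,1\}$ be the parity of $|(S_1\cup I_1)\cap P|$, and consider the subgraph of $G$ induced by $S_1\cup I_1\cup\{u_i\}$. In this subgraph the degree of $u_i$ has parity $i=\ell(u_i)$, every vertex of $I_1$ has degree $1$, and every $y\in S_1$ has degree $d(y,S_1)+[y\in P]\equiv\ell(y)$. Hence this set is $\ell$-admissible as well.

Let $k=\max\{|I_0|,|I_1|+1\}$. Then $k\ge 1$ and $n-n'=|I|+2\le 2k+1\le 3k$. Taking the better of the two sets, we obtain
$$
h_\ell(G)\ge \frac{2n'}{7}+k\ge \frac{2n'}{7}+\frac{n-n'}{3}\ge\frac{2n}{7}\,.
$$
This proves Theorem \ref{labelled}, and with it Theorem \ref{main}.\hfill$\Box$

\end{document}
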